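\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\XX}{\mathcal X}
\newcommand{\norm}{\mathcal N}
\newcommand{\gp}{\mathfrak p}
\newcommand{\h}{\mathrm h}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title{Primitive divisors of Laurent polynomials\\ at torsion points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be an absolutely irreducible atoral Laurent polynomial in $d\ge2$
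variables, with algebraic coefficients and with Newton polytope of
dimension~$d$. We show that, for every torsion point $\zeta$ outside finitely
many proper algebraic subgroups, $P(\zeta)$ has a prime divisor whose residue
characteristic $p$ does not divide the order $N$ of $\zeta$, and satisfies
$p>N^{1/(2d)-\varepsilon}$. This carries the theorems of Bang, Zsigmondy and
Schinzel over to several variables, and gives Ih's conjecture for these
divisors with a polynomial bound.

\medskip
2020 \emph{Mathematics Subject Classification}: Primary 11R18; Secondary
11G50, 11R06.

\emph{Key words and phrases}: primitive divisors, torsion points, Ih's
conjecture, Gaussian periods.
\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

Let $K\subset\C$ be a number field and
$P\in K[x_1^{\pm1},\ldots,x_d^{\pm1}]$. Let $\zeta=(\zeta_1,\ldots,\zeta_d)$
be a torsion point of $\Gm^d$, of order $N$, with $P(\zeta)\ne0$. We call a
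prime $\gp$ of $K(\zeta)$ a \emph{primitive divisor} of $P(\zeta)$ if
$$
\nu_\gp(P(\zeta))>0,\qquad \gp\nmid N.
$$
Thus, modulo $\gp$, the point $\zeta$ falls on the hypersurface $P=0$ without
acquiring any new multiplicative relation. For $P=x-\gamma$ this forces
$\gamma$ to have order exactly $N$ modulo $\gp$. By the work of
Bang~\cite{Ba}, Zsigmondy~\cite{Zs} and Schinzel~\cite{Sc}, such primes exist
for all large $N$, unless $\gamma$ is zero or a root of unity. Our subject is
the existence of primitive divisors when $d\ge2$.

Two obstructions appear at once. To describe them, put
$$
\delta(\zeta)=\min\{|\bb| : \bb\in\Z^d,\ \bb\ne0,\
\zeta_1^{b_1}\cdots\zeta_d^{b_d}=1\},
$$
where $|\cdot|$ is the maximum norm. We have $\delta(\zeta)\le N$, and the
points with $\delta(\zeta)<B$ lie in finitely many proper algebraic subgroups.

\begin{example}
Let $P=1+x_1+x_2$ and $\zeta=(\xi,\xi^2)$, where $\xi$ has order $N>1$ prime
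to~$3$. Then $P(\zeta)=(\xi^3-1)/(\xi-1)$ is a unit. So we must ask that
$\delta(\zeta)$, and not only $N$, be large.
\end{example}

\begin{example}
Let $d=2$ and $P=x_1-2$. Take $\zeta_1$ of order $m$ and $\zeta_2$ of order
$m^2(2^m-1)$. Then $\delta(\zeta)=m$, but every prime dividing $P(\zeta)$
divides $N$. So $P$ must really involve $d$ variables.
\end{example}

Accordingly, we call $P$ \emph{admissible} if $d\ge2$, if $P$ is irreducible
over $\bar\Q$, and if its Newton polytope has dimension $d$. We call it
\emph{atoral} if, for every embedding $\sigma:K\hookrightarrow\C$, the zeros
of $P^\sigma$ with $|x_1|=\cdots=|x_d|=1$ are not Zariski dense in the
hypersurface $P^\sigma=0$. These points are also zeros of
$\overline{P^\sigma}(x_1^{-1},\ldots,x_d^{-1})$. Hence an admissible $P$ is
atoral as soon as its Newton polytope is not centrally symmetric.

\begin{theorem}\label{tmain}
Let $P$ be admissible and atoral, and let $0<\kappa<1/(2d)$. There exists $B$
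such that, for every torsion point $\zeta$ with $\delta(\zeta)\ge B$, the
number $P(\zeta)$ is non-zero and has a primitive divisor. Moreover, this
divisor can be chosen above a rational prime
$$
p>N^\kappa,
$$
where $N$ is the order of $\zeta$.
\end{theorem}

The closest earlier results concern Ih's conjecture. For $\Gm^d$ it predicts
that, given a finite set $S$ of rational primes, the torsion points at which
$P$ takes an $S$-unit value are not Zariski dense, unless $P=0$ is a union of
torsion cosets. Baker, Ih and Rumely~\cite{BIR} proved it for $d=1$. For atoral
polynomials, Dimitrov and Habegger~\cite{DH} treated units, and
Schefer~\cite{Sch} treated $S$-units by means of a $p$-adic equidistribution
theorem. See~\cite{JLS} for the conjecture on abelian varieties, and
\cite{Si} for a different notion of primitive divisor in several variables.

In these results the set of primes is fixed beforehand. They do not produce a
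primitive divisor, because the primes dividing $N$ move with $\zeta$, and
neither their size nor their number is bounded in terms of $\delta(\zeta)$.
Theorem~\ref{tmain} allows $S$ to contain all of them, together with all primes
up to $N^\kappa$. In particular, if $S\ne\varnothing$, if $P(\zeta)$ is an
$S$-unit and if $\delta(\zeta)\ge B$, then
$$
N<(\max S)^{1/\kappa},
$$
with $B$ independent of $S$.

The main step does not need $P$ to be atoral. Write $\nu_\gp(P)$ for the least
valuation of a coefficient of $P$. Recall that $P(\zeta)\ne0$ for large
$\delta(\zeta)$, by Laurent's theorem~\cite{La}.

\begin{theorem}\label{tfinite}
Let $P$ be admissible and $0<\kappa<1/(2d)$. Then, as
$\delta(\zeta)\to\infty$,
$$
\frac1{[K(\zeta):\Q]}\sum_{p\mid N\ \text{or}\ p\le N^\kappa}\ \sum_{\gp\mid p}
\bigl(\nu_\gp(P(\zeta))-\nu_\gp(P)\bigr)\log\norm\gp\longrightarrow0 .
$$
\end{theorem}

We cannot remove the atoral hypothesis from Theorem~\ref{tmain}. It is used
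only at the infinite places, where we quote~\cite{DH}. Conjecture~1.3
of~\cite{DH}, which remains open, would make it unnecessary.

In Bang's theorem the primitive divisors satisfy $p\equiv1\bmod N$. In several
variables this is no longer automatic, since the residue degree of a primitive
divisor is not bounded a priori. We recover it for most $N$. Let $s(N)$ be the
number of subgroups of prime order in $(\Z/N\Z)^\times$, and consider the group
$$
\Sigma(\zeta)=\{\sigma\in\mathrm{Gal}(K(\zeta)/K):
\text{$\sigma(P(\zeta))/P(\zeta)$ is a root of unity}\}.
$$

\begin{theorem}\label{tsplit}
In Theorem~\ref{tmain}, suppose in addition that $P(x_1^m,\ldots,x_d^m)$ is
irreducible over $\bar\Q$ for every $m\ge1$. If $\delta(\zeta)$ is large enough
and $s(N)\le N^\kappa$, then the primitive divisor can be chosen so that its
decomposition group over $K$ is contained in $\Sigma(\zeta)$.
\end{theorem}

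If $N^*$ is the exponent of $(\Z/N\Z)^\times$, then
$s(N)\le2\omega(\varphi(N))\varphi(N)/N^*$. So the condition
$s(N)\le N^\kappa$ holds for all large prime powers and, by~\cite{EPS}, for all
$N$ outside a set of density zero. Here are some concrete consequences.

\begin{corollary}\label{csums}
\begin{enumerate}
\item Let $c_0,\ldots,c_d$ be distinct positive integers, $d\ge2$. If $\zeta$
has prime order $N$ and $\delta(\zeta)$ is large enough, then the norm of
$c_0+c_1\zeta_1+\cdots+c_d\zeta_d$ has a prime factor $p\equiv1\bmod N$.
\item Let $f$ be an odd prime. For every large prime $\ell\equiv1\bmod f$, the
norm of the Gaussian period
$$
\sum_{g\bmod\ell,\ g^f=1}e^{2\pi ig/\ell}
$$
has a prime factor $p$ with $p^f\equiv1\bmod\ell$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{corders}
For all but finitely many pairs of positive integers $(m,n)$ with $m\ne2,3$ and
$n\ne1,6$, some finite field contains an element $x$ such that $x$ and $x+1$
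have multiplicative orders $m$ and $n$, respectively.
\end{corollary}

The four excluded values cannot be admitted: $m=2$ gives $x+1=0$, $n=1$ gives
$x=0$, $m=3$ forces $n\in\{3,6\}$, and $n=6$ forces $m=3$.

The idea of the proof is this. A prime that divides $P(\zeta)$ and is fixed by
an automorphism $\sigma$ also divides $\sigma(P(\zeta))$. We show that the
common part of these two numbers is negligible, with a saving of a power of $N$
rather than of $\delta(\zeta)$, once a small factor independent of $\sigma$ is
set aside. We can therefore sum over many $\sigma$. Drawing a second equation
from the decomposition group is a familiar device: see~\cite{TV} for the finite
places and~\cite{DH} for the infinite ones. Restricting to a short
one-parameter coset, with the help of a theorem of Bombieri, Masser and
Zannier, is a technique from~\cite{Ha,DH}.

As usual, $\varphi$ is Euler's function, $\omega$ counts distinct prime
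factors, and $\mu_M$ is the group of $M$th roots of unity. For $\tau\in\Gm$,
$z\in\Gm^n$ and $\ba\in\Z^n$ we write
$\tau^\ba=(\tau^{a_1},\ldots,\tau^{a_n})$ and
$z^\ba=z_1^{a_1}\cdots z_n^{a_n}$. Constants may depend on the polynomials, on
$K$ and on $\kappa$, but never on the torsion point, a prime or an
automorphism.

Section~\ref{sheights} sets up the local notation. The estimate for common
divisors is proved in Section~\ref{sgcd} and applied to pairs of conjugates in
Section~\ref{sconj}. The theorems are deduced in Sections~\ref{sproofs}
and~\ref{ssplit}, and the corollaries in Section~\ref{scor}.

\section{Heights}\label{sheights}

We work in a number field $L$, Galois over $\Q$, which contains all the numbers
under discussion. Its absolute values extend the standard ones on $\Q$, and the
place $v$ has weight $w_v=[L_v:\Q_v]/[L:\Q]$. None of the weighted sums below
changes when $L$ is enlarged. The absolute logarithmic height is denoted
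by~$\h$. \emph{Unless we say otherwise, $v$ runs over the finite places only.}

A \emph{system} is a finite list $\FF=(F_1,\ldots,F_r)$ of non-zero elements of
$\bar\Q[t_1^{\pm1},\ldots,t_n^{\pm1}]$. It is \emph{coprime} if no irreducible
element of this ring divides all the $F_i$. Let $|\FF|_v$ be the largest
$v$-adic absolute value of a coefficient. For a torsion point $z$ which is not
a common zero, put
$$
\lambda_v(\FF,z)=\log\frac{|\FF|_v}{\max_i|F_i(z)|_v}\ge0,\qquad
\Lambda(\FF,z)=\sum_vw_v\lambda_v(\FF,z).
$$
So $\Lambda$ measures the greatest common divisor of the $F_i(z)$. It does not
change if $z$ is replaced by a conjugate over a field containing the
coefficients.

For $\ba\in\Z^n$, split each $F_i$ into its \emph{$\ba$-components}, by
collecting the monomials $t^\bb$ with the same value of $\ba\cdot\bb$. These
components form a system $\FF^\ba$ with the same coefficients as $\FF$. Only
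finitely many systems arise in this way, and they are coprime if $\FF$ is. By
the ultrametric inequality,
\begin{equation}\label{emono}
\lambda_v(\FF^\ba,z)\le\lambda_v(\FF,z).
\end{equation}

\begin{lemma}\label{lheight}
Let $F$ be a member of $\FF$, let $z$ be a torsion point, and let $\ba\ne0$.
Suppose that $f(T)=F(zT^\ba)$ is not the zero polynomial. Then $f$ has
$O(|\ba|)$ non-zero roots, counted with multiplicity, and the sum of their
heights is $O(1)$. Also,
$$
\h(f(\tau))\ll|\ba|\,\h(\tau)+1\qquad(\tau\in\bar\Q^\times).
$$
\end{lemma}

\begin{proof}
The exponents of $f$ lie in an interval $[-\Delta,\Delta]$ with
$\Delta\ll|\ba|$, which bounds the number of roots. Put $k_v=1$ for finite $v$,
and let $k_v$ be the number of terms of $F$ for infinite $v$. If $c$ is the
leading coefficient of $f$, then at every place
$$
|c|_v\prod_{f(\tau)=0}\max\{1,|\tau|_v\}\le k_v|\FF|_v,
$$
because the left side is the Gauss norm or the Mahler measure of $f$. We take
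logarithms and sum over all places; the product formula gives the second
assertion. The last one follows in the same way from
$|f(\tau)|_v\le k_v|\FF|_v\max\{|\tau|_v,|\tau|_v^{-1}\}^\Delta$.
\end{proof}

\section{Common divisors at a torsion point}\label{sgcd}

We need the following result of Bombieri, Masser and Zannier
\cite[Theorem~1.6]{BMZ}. (It is vacuous for $n=1$.)

\begin{theorem}\label{tbmz}
Let $F,G\in\bar\Q[t_1^{\pm1},\ldots,t_n^{\pm1}]$ be coprime. There exists $B_0$
with the following property. If $z$ is a torsion point, $\ba\in\Z^n$,
$\tau\in\C^\times$ and $F(z\tau^\ba)=G(z\tau^\ba)=0$, then
$(z\tau^\ba)^\bb=1$ for some $\bb\in\Z^n$ with $0<|\bb|\le B_0$.
\end{theorem}

The same holds for the common zeros of any coprime system. Indeed, take $F=F_1$
and, for $G$, a linear combination of the $F_i$ which is divisible by no
irreducible factor of $F_1$.

\begin{proposition}\label{pgcd}
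Let $\FF$ be a coprime system in $n\ge1$ variables. There exists $B$ such that
a torsion point $z$ with $\delta(z)\ge B$ is not a common zero, and has the
following property. If $N$ is its order, then for some non-zero $\ba\in\Z^n$
\begin{equation}\label{egcd}
\Lambda(\FF,z)-\Lambda(\FF^\ba,z)\ll N^{-1/n}(\log N)^2,
\end{equation}
and the subgroup $\{\tau^\ba:\tau\in\Gm\}$ contains a power of $z$ of order
$\gg N^{1/n}$.
\end{proposition}

\subsection{Proof of Proposition~\ref{pgcd}}

Let $K$ contain the coefficients of $\FF$, and take $B>\max\{B_0,2\}$. By
Theorem~\ref{tbmz} with $\tau=1$, neither $z$ nor any conjugate of $z$ is a
common zero.

\subsubsection{Choosing the direction}

Put $Q=\lceil N^{1/n}\rceil-1$, so that $Q^n<N$. By the box principle, applied
to the $N$ powers of $z$, one of them has the form
$$
z^k=(e^{2\pi i\theta_1},\ldots,e^{2\pi i\theta_n}),\qquad 0<|\theta|\le1/Q.
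$$
Let $M$ be the order of $z^k$, and put $\ba=M\theta\in\Z^n$. Then
\begin{equation}\label{ea}
1\le|\ba|\ll MN^{-1/n}.
\end{equation}
In particular $M\gg N^{1/n}$, which is the last assertion of the proposition.

As $\xi$ runs over $\mu_M$, the point $z\xi^\ba$ runs exactly once over the
powers $z^u$ with $u\equiv1\bmod N/M$. The invertible classes among these $u$
form a subgroup of $(\Z/N\Z)^\times$ of order
$\varphi(N)/\varphi(N/M)\ge\varphi(M)$. Let $\Xi$ be the set of $\xi\in\mu_M$
for which $z\xi^\ba$ is conjugate to $z$ over $K$. Since
$\mathrm{Gal}(K(z)/K)$ has index at most $[K:\Q]$ in $(\Z/N\Z)^\times$, we get
\begin{equation}\label{exi}
\#\Xi\gg\varphi(M),\qquad
\Lambda(\FF,z\xi^\ba)=\Lambda(\FF,z)\quad(\xi\in\Xi).
\end{equation}

\subsubsection{Passing to the roots}

Put $f_i(T)=F_i(zT^\ba)$. The coefficients of these polynomials are the values
at $z$ of the members of $\FF^\ba$. Let $Z$ be the list, with multiplicities,
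of the non-zero roots of those $f_i$ which are not identically zero. For
$\xi\in\Xi$ and $\tau\in Z$ put
\begin{align*}
d_v(\xi,\tau)&=\log\frac{\max\{1,|\tau|_v\}}{|\xi-\tau|_v}\in[0,\infty],\\
m_v(\xi,\tau)&=\min\{d_v(\xi,\tau),\lambda_v(\FF,z\xi^\ba)\}.
\end{align*}
Given $v$, choose $i$ for which the Gauss norm $|f_i|_v$ is largest. By Gauss's
lemma,
$$
\lambda_v(\FF,z\xi^\ba)\le\log\frac{|\FF|_v}{|f_i(\xi)|_v}
=\lambda_v(\FF^\ba,z)+\sum_{f_i(\tau)=0}d_v(\xi,\tau).
$$
All terms on the right are non-negative. So the inequality survives if we
truncate each $d_v$ at the value of the left side, and we obtain
\begin{equation}\label{eroots}
\lambda_v(\FF,z\xi^\ba)\le\lambda_v(\FF^\ba,z)+\sum_{\tau\in Z}m_v(\xi,\tau).
\end{equation}

\subsubsection{The contribution of one root}

We claim that, for every $\tau\in Z$,
\begin{equation}\label{eone}
\sum_vw_v\sum_{\xi\in\Xi}m_v(\xi,\tau)\ll|\ba|\,\h(\tau)+\log(2M).
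\end{equation}

Suppose first that all the $f_i$ vanish at $\tau$. Then $\tau\notin\Xi$.
Theorem~\ref{tbmz} gives $z^\bb\tau^{\ba\cdot\bb}=1$ with
$0<|\bb|<\delta(z)$. Hence $\ba\cdot\bb\ne0$, and $\tau$ is a root of unity.
The number
$$
\beta=\prod_{\xi\in\mu_M,\ \xi\ne\tau}(\tau-\xi)
$$
is non-zero and equals either $\tau^M-1$ or $M\tau^{M-1}$. Its factors are
algebraic integers, so the left side of~\eqref{eone} is at most
$-\sum_vw_v\log|\beta|_v$. By the product formula this does not exceed
$\log(2M)$.

Now suppose that $f(\tau)\ne0$, where $f$ is one of the $f_i$. If
$|\tau|_v\ne1$, then $d_v(\xi,\tau)=0$ for all $\xi$. If $|\tau|_v=1$, then
$$
|f(\tau)|_v\le\max\{|f(\xi)|_v,\ |\FF|_v|\tau-\xi|_v\}
\le|\FF|_v\,e^{-m_v(\xi,\tau)}.
$$
We use this for an element $\xi_0\in\Xi$ which is $v$-adically nearest to
$\tau$. Every other $\xi\in\Xi$ satisfies $|\xi-\xi_0|_v\le|\xi-\tau|_v$, so
together they contribute at most
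$$
-\sum_{\xi\in\mu_M,\ \xi\ne\xi_0}\log|\xi-\xi_0|_v=-\log|M|_v.
$$
Thus, for every $v$,
$$
\sum_{\xi\in\Xi}m_v(\xi,\tau)\le
\log^+|\FF|_v+\log^+|f(\tau)|_v^{-1}-\log|M|_v .
$$
The weighted sum over $v$ is at most $\h(f(\tau))+\log M+O(1)$, and
\eqref{eone} follows from Lemma~\ref{lheight}.

To finish, we sum~\eqref{eroots} over $v$ and over $\xi\in\Xi$. By
\eqref{exi}, \eqref{eone} and Lemma~\ref{lheight},
$$
\varphi(M)\bigl(\Lambda(\FF,z)-\Lambda(\FF^\ba,z)\bigr)
\ll|\ba|\sum_{\tau\in Z}\h(\tau)+\#Z\cdot\log(2M)\ll|\ba|\log(2M).
$$
Since $M\le N$ and $M/\varphi(M)\ll\log N$, estimate~\eqref{ea} now
gives~\eqref{egcd}. \qed

\subsection{A qualitative consequence}

\begin{corollary}\label{cgcd}
If $\FF$ is coprime, then $\Lambda(\FF,z)\to0$ as $\delta(z)\to\infty$.
\end{corollary}

\begin{proof}
We use induction on $n$. For $n=0$ the $F_i$ are constants and $\Lambda=0$. Let
$n\ge1$. By Proposition~\ref{pgcd}, it suffices to treat each of the finitely
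many systems $\FF^\ba$ with $\ba\ne0$. Fix one of them. After multiplying its
members by monomials and applying a fixed automorphism of $\Gm^n$, we may
assume that it involves only $t_1,\ldots,t_{n-1}$. These operations preserve
coprimality, the value of $\Lambda$ and the condition $\delta(z)\to\infty$.
Dropping the last coordinate of $z$ does not decrease $\delta$, so the
induction hypothesis applies.
\end{proof}

\section{Common divisors of two conjugates}\label{sconj}

From now on $P$ is admissible, $\delta(\zeta)$ is large, and $N$ is the order
of $\zeta$. Put
$$
e_v(\zeta)=\sum_I\lambda_v\bigl((P,P_I),\zeta\bigr),
$$
where $P_I$ runs over the sums of some, but not all, of the terms of $P$. Each
pair $(P,P_I)$ is coprime. Indeed, otherwise $P_I=PG$ for some $G$. The Newton
polytope of $P_I$ would then be the sum of those of $P$ and $G$, while being
contained in that of $P$. So $G$ would be constant, which is absurd. By
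Corollary~\ref{cgcd},
\begin{equation}\label{ee}
\sum_vw_ve_v(\zeta)\to0\qquad(\delta(\zeta)\to\infty).
\end{equation}

For an embedding $\sigma:K(\zeta)\hookrightarrow\bar\Q$, let $T_\sigma$ be the
set of finite places $v$ with
$$
|P^\sigma|_v=|P|_v,\qquad|\sigma(P(\zeta))|_v=|P(\zeta)|_v.
$$

\begin{proposition}\label{pconj}
There is a finite set $\RR\subset\Z[T]$ of polynomials of degree $d$ with the
following property. Let $\delta(\zeta)$ be large enough, let $\sigma$ be as
above, and write $\sigma(\zeta)=\zeta^u$ with $u\in\Z$. Assume that one of the
following holds:
\begin{enumerate}
\item[\rm(i)] $N\nmid R(u)$ for every $R\in\RR$;
\item[\rm(ii)] all the $P(x_1^m,\ldots,x_d^m)$ are irreducible over $\bar\Q$,
the embedding $\sigma$ is the identity on $K$, and
$\sigma(P(\zeta))/P(\zeta)$ is not a root of unity.
\end{enumerate}
Then
\begin{equation}\label{econj}
\sum_{v\in T_\sigma}w_v\max\{0,\ \lambda_v(P,\zeta)-e_v(\zeta)\}
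\ll N^{-1/(2d)}(\log N)^2.
\end{equation}
\end{proposition}

We would like to apply Proposition~\ref{pgcd} at the point
$(\zeta,\zeta^u)\in\Gm^{2d}$. This point may satisfy short multiplicative
relations, so we first pass to a suitable torsion coset.

\subsection{Two lemmas on torsion cosets}

A torsion coset is a translate of a subtorus by a torsion point. For each
torsion coset $X\subset\Gm^d\times\Gm^d$ we fix, once and for all, a
parametrization
$$
\Gm^n\to X,\qquad t\mapsto\bigl(\eta_1\phi_1(t),\ \eta_2\phi_2(t)\bigr),
$$
where $n=\dim X$, the point $(\eta_1,\eta_2)$ is torsion, and
$(\phi_1,\phi_2)$ is an injective homomorphism.

\begin{lemma}\label{lcover}
Let a number $B_X$ be assigned to each torsion coset $X$. There is a finite
family $\XX$ of torsion cosets such that every torsion point of $\Gm^{2d}$ lies
on some $X\in\XX$ for which either $\dim X=0$, or the parameter $t$ of the
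point satisfies $\delta(t)\ge B_X$.
\end{lemma}

\begin{proof}
Begin with $X=\Gm^{2d}$. The points of $X$ with $\delta(t)<B_X$ lie on finitely
many torsion cosets of smaller dimension. Repeat the argument with each of
them. The process stops after at most $2d$ rounds.
\end{proof}

\begin{lemma}\label{lfactor}
Suppose that $\phi_1$ and $\phi_2$ are surjective, and let $P'$ be a conjugate
of $P$. If the polynomials
\begin{equation}\label{eff}
F_1(t)=P(\eta_1\phi_1(t)),\qquad F_2(t)=P'(\eta_2\phi_2(t))
\end{equation}
are not coprime, then $n=d$.
\end{lemma}

\begin{proof}
Let $W$ be a common irreducible component of their zero sets, and let $H$ be
the identity component of $\ker\phi_1$. The connected group $H$ stabilizes the
zero set of $F_1$, and hence $W$. The fibres of $\phi_2$ have dimension $n-d$,
so $\eta_2\phi_2(W)$ has dimension at least $d-1$. It is therefore dense in the
irreducible hypersurface $P'=0$, and this hypersurface is stable under the
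subtorus $\phi_2(H)$. As the Newton polytope of $P'$ lies in no hyperplane,
$\phi_2(H)$ is trivial. Since $(\phi_1,\phi_2)$ is injective, $H$ is trivial,
that is, $n=d$.
\end{proof}

\subsection{Proof of Proposition~\ref{pconj}}

If $\phi_1$ and $\phi_2$ are surjective, choose $B_X$ so that
Proposition~\ref{pgcd} holds with $B=B_X$ for all those of the finitely many
pairs~\eqref{eff} which are coprime. Otherwise put $B_X=1$. Let $\XX$ be given
by Lemma~\ref{lcover}, and let $X\in\XX$ and $t$ correspond to the point
$(\zeta,\zeta^u)$:
$$
\zeta=\eta_1\phi_1(t),\qquad\zeta^u=\eta_2\phi_2(t).
$$
Since $\XX$ is finite and $\delta(\zeta)=\delta(\zeta^u)$ is large, both
$\phi_1$ and $\phi_2$ are surjective. Let $q$ be the order of
$(\eta_1,\eta_2)$. It is bounded, and the order of $t$ lies between $N/q$ and
$qN$. Let $\FF=(F_1,F_2)$ be the pair~\eqref{eff} with $P'=P^\sigma$. Then
$$
F_1(t)=P(\zeta),\qquad F_2(t)=\sigma(P(\zeta)).
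$$
By surjectivity, distinct monomials remain distinct after the substitutions.
Hence the coefficients of $F_1$ and $F_2$ are those of $P$ and $P^\sigma$,
multiplied by roots of unity.

\subsubsection{The system $\FF$ is coprime}

Suppose it is not. By Lemma~\ref{lfactor} we have $n=d$, so $\phi_1,\phi_2$ are
given by non-singular integer matrices $A_1,A_2$. The polynomial
$$
R_X(T)=q\det(TA_1-A_2)
$$
has degree $d$. We define $\RR$ to be the set of the $R_X$, for all $X\in\XX$
of dimension $d$ with both projections surjective. The point $t$ is killed by
the endomorphism $q(uA_1-A_2)$, and hence by the integer $R_X(u)$. This integer
kills $\eta_1$ too, so $N\mid R_X(u)$. Thus (i) fails.

Now assume (ii). For $i=1,2$, the composition of $\phi_i$ with a suitable
isogeny is the $m$th power map for some $m$. So $F_i$ pulls back to a translate
of $P(x_1^m,\ldots,x_d^m)$, and must be irreducible. It follows that $F_2$
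equals $F_1$ times a monomial and a constant $c$. Since $P^\sigma=P$, comparing
the products of all the coefficients shows that $c$ is a root of unity. Then
$F_2(t)/F_1(t)$ is a root of unity, contrary to (ii).

\subsubsection{The estimate}

We may now apply Proposition~\ref{pgcd} to $\FF$ and $t$. Let $\ba$ be the
resulting vector, and write $\phi_1(\tau^\ba)=\tau^{\ba'}$ with $\ba'\in\Z^d$.

We claim that $\ba'\ne0$. Otherwise $\phi_1(t^k)=1$ for a power $t^k$ of order
$\gg N^{1/(2d)}$. Then $\zeta^{kq}=1$, so both $\phi_1$ and $\phi_2$ kill
$t^{kq}$, and $t^{kq}=1$. This is impossible for large $N$, because $q$ is
bounded.

As the Newton polytope of $P$ has dimension $d$, the claim shows that $F_1$ has
at least two $\ba$-components. Their values at $t$ are of the form $P_I(\zeta)$
and add up to $P(\zeta)$. Consequently, for $v\in T_\sigma$,
$$
\lambda_v(\FF,t)=\lambda_v(P,\zeta),\qquad
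\lambda_v(\FF^\ba,t)\le e_v(\zeta).
$$
In view of~\eqref{emono}, the left side of~\eqref{econj} is at most
$\Lambda(\FF,t)-\Lambda(\FF^\ba,t)$. We conclude by~\eqref{egcd}, since
$n\le2d$. \qed

\section{Proof of Theorems~\ref{tmain} and~\ref{tfinite}}\label{sproofs}

\subsection{Small and ramified primes}

Let $S_N$ be the set of primes $p$ with $p\mid N$ or $p\le N^\kappa$. In the
notation of Section~\ref{sheights}, Theorem~\ref{tfinite} says that
\begin{equation}\label{esmall}
\sum_{p\in S_N}\sum_{v\mid p}w_v\lambda_v(P,\zeta)\to0.
\end{equation}

Write $N=p^kN'$ with $p\nmid N'$. The decomposition group $D_p$ of $p$ in
$\Q(\zeta)=\Q(\mu_N)$ consists of the classes in $(\Z/N\Z)^\times$ which are
congruent modulo $N'$ to a power of $p$.

\begin{lemma}\label{lu}
If $N$ is large enough, then for every $p\in S_N$ there is $u_p\in D_p$ such
that $N\nmid R(u_p)$ for all $R\in\RR$.
\end{lemma}

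\begin{proof}
Fix an integer $C\ge2$ exceeding all the real roots of the polynomials in
$\RR$. Let $C'$ be an upper bound for all $|R(C)|$ and $|R(C+1)|$. Let $p^j$ be
the least power of $p$ which is at least $C$. Then
\begin{equation}\label{er}
0<|R(p^j)|\ll p^d\qquad(R\in\RR).
\end{equation}

If $p\nmid N$, then $p^d\le N^{1/2}$, and by~\eqref{er} we may take $u_p=p^j$.

If $1<p^k\le C'$, take $u_p\equiv1\bmod p^k$ and $u_p\equiv p^j\bmod N'$. Here
$p$ is bounded and $N'\ge N/C'$, so~\eqref{er} gives $N'\nmid R(u_p)$.

If $p\mid N$ and $p^k>C'$, choose $u\in\{C,C+1\}$ prime to $p$, and take
$u_p\equiv u\bmod p^k$ and $u_p\equiv1\bmod N'$. Then $p^k\nmid R(u_p)$.
\end{proof}

Let $v$ lie above $p\in S_N$. The decomposition group of $v$ in
$\mathrm{Gal}(L/\Q)$ maps onto $D_p$, and its elements preserve $|\cdot|_v$.
Hence $v\in T_\sigma$ for one of the at most $[K:\Q]$ embeddings $\sigma$ of
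$K(\zeta)$ with $\sigma(\zeta)=\zeta^{u_p}$. So the places
in~\eqref{esmall} are covered by $O(N^\kappa)$ sets $T_\sigma$, and case~(i) of
Proposition~\ref{pconj} applies to each. The left side of~\eqref{esmall} is
therefore at most
$$
\sum_vw_ve_v(\zeta)+O\bigl(N^{\kappa-1/(2d)}(\log N)^2\bigr).
$$
Note that the first term occurs only once, because $e_v(\zeta)$ does not depend
on $\sigma$. Both terms tend to zero, by~\eqref{ee} and because
$N\ge\delta(\zeta)$. This proves Theorem~\ref{tfinite}. \qed

\subsection{All primes together}

Let $\mathrm m(F)$ be the logarithmic Mahler measure of $F$, that is, the mean
of $\log|F|$ over the unit torus. The following is contained in
\cite[Theorem~1.1]{DH}.

\begin{theorem}[Dimitrov and Habegger]\label{tdh}
Let $F\in\bar\Q[x_1^{\pm1},\ldots,x_d^{\pm1}]$ be such that its zeros on the
unit torus lie in an algebraic set of codimension at least~$2$. Then the
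average of $\log|F|$ over the conjugates of $\zeta$ over $\Q$ tends to
$\mathrm m(F)$ as $\delta(\zeta)\to\infty$.
\end{theorem}

\begin{proposition}\label{ptotal}
If $P$ is admissible and atoral, then $\Lambda(P,\zeta)$ tends to a positive
limit as $\delta(\zeta)\to\infty$.
\end{proposition}

\begin{proof}
The conjugates of $\zeta$ over $\Q$ fall into at most $[K:\Q]$ Galois orbits
over $K$, all of the same size. Each of these orbits becomes equidistributed on
the unit torus; see \cite[Section~3]{DH}. Let $\sigma$ be an embedding of $K$.
The function $\log|P^\sigma|$ is upper semicontinuous, so its average over each
orbit is at most $\mathrm m(P^\sigma)+o(1)$. By Theorem~\ref{tdh}, the mean of
these averages is $\mathrm m(P^\sigma)+o(1)$. Hence each of them tends to
$\mathrm m(P^\sigma)$.

The extensions of $\sigma$ to $K(\zeta)$ send $\zeta$ to the points of one such
orbit. So the product formula gives
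$$
\Lambda(P,\zeta)\to\sum_vw_v\log|P|_v+
\frac1{[K:\Q]}\sum_\sigma\mathrm m(P^\sigma)=\frac{\mathrm m(P_0)}{[K:\Q]}.
$$
Here $P_0$ is a constant multiple of $\prod_\sigma P^\sigma$ with coprime
integer coefficients, and the equality is Gauss's lemma. We have
$\mathrm m(P_0)\ge0$. By Kronecker's theorem in several variables~\cite{Bo},
equality holds only if $P_0$ is, up to a sign and a monomial, a product of
cyclotomic polynomials evaluated at monomials. Its irreducible factor $P$ would
then be a binomial, and a binomial is not admissible.
\end{proof}

\paragraph{Proof of Theorem~\ref{tmain}.}
Compare Proposition~\ref{ptotal} with~\eqref{esmall}. When $\delta(\zeta)$ is
large, there must be a place $v$, above a prime $p\notin S_N$, with
$\lambda_v(P,\zeta)>0$. Since $p>N^\kappa$ is large, $|P|_v=1$, and so
$|P(\zeta)|_v<1$. The prime of $K(\zeta)$ below $v$ has the required
properties. \qed

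\section{Proof of Theorem~\ref{tsplit}}\label{ssplit}

Put $G=\mathrm{Gal}(K(\zeta)/K)\subset(\Z/N\Z)^\times$ and
$\Sigma=\Sigma(\zeta)$. A quotient of a finite abelian group is isomorphic to a
subgroup of it. Hence $G/\Sigma$ has $s\le s(N)$ subgroups of prime order.
Choose $\sigma_1,\ldots,\sigma_s\in G\smallsetminus\Sigma$ whose classes
generate these subgroups.

For a finite place $v$, let $G_v\subset G$ be the decomposition group of the
prime of $K(\zeta)$ below $v$. If $G_v\not\subset\Sigma$, then the image of
$G_v$ in $G/\Sigma$ contains a subgroup of prime order. So
$\sigma_i=\sigma'\sigma''$ for some $i$, with $\sigma'\in G_v$ and
$\sigma''\in\Sigma$. It follows that
$$
|\sigma_i(P(\zeta))|_v=|\sigma''(P(\zeta))|_v=|P(\zeta)|_v,
$$
that is, $v\in T_{\sigma_i}$. Case~(ii) of Proposition~\ref{pconj} applies to
each $\sigma_i$, and gives
$$
\sum_{G_v\not\subset\Sigma}w_v\lambda_v(P,\zeta)\le
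\sum_vw_ve_v(\zeta)+O\bigl(s(N)N^{-1/(2d)}(\log N)^2\bigr).
$$
This tends to zero when $s(N)\le N^\kappa$. We discard these places along with
those in~\eqref{esmall}, and conclude as in the proof of Theorem~\ref{tmain}.
\qed

\section{Proof of Corollaries~\ref{csums} and~\ref{corders}}\label{scor}

Let $P=c_0+c_1x_1+\cdots+c_dx_d$, with $d\ge2$ and non-zero integers $c_i$. Its
Newton polytope is a simplex, so $P$ is admissible and atoral. The polynomials
$P(x_1^m,\ldots,x_d^m)$ define smooth projective hypersurfaces, and so are
irreducible. Thus Theorems~\ref{tmain} and~\ref{tsplit} apply with $K=\Q$.

\subsection{Sums of roots of unity}

For $p\nmid N$ the decomposition group is generated by $p\bmod N$. So we need
to determine $\Sigma(\zeta)$. Put $\zeta_0=1$. If $u\in\Sigma(\zeta)$, then
$$
\sum_{i=0}^dc_i\zeta_i^u-\sum_{i=0}^dc_i\xi\zeta_i=0
$$
for some root of unity $\xi$. We split this into minimal vanishing subsums. By
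Mann's theorem~\cite{Ma}, the quotient of two roots of unity in the same
minimal subsum has order dividing $\prod_{p\le2d+2}p$. But $\zeta_i/\zeta_j$
has order at least $\delta(\zeta)$ when $i\ne j$. Hence, for large
$\delta(\zeta)$, each subsum consists of one term from each of the two sums.
This means that, for some permutation $\pi$,
\begin{equation}\label{eperm}
c_i\zeta_i^u=\xi c_{\pi(i)}\zeta_{\pi(i)}\qquad(i=0,\ldots,d).
\end{equation}
If the $c_i$ are distinct and positive, then $\pi$ is the identity. Taking
$i=0$ gives $\xi=1$, and then $u=1$. This proves the first part of
Corollary~\ref{csums}.

For the second part, let $g$ have order $f$ modulo $\ell$, and put
$\rho=e^{2\pi i/\ell}$. Take $d=f-1$, all $c_j=1$, and
$\zeta_j=\rho^{g^j-1}$. The Gaussian period is $\rho P(\zeta)$. Suppose that
$\zeta^\bb=1$ with $\bb\ne0$. The non-zero polynomial $\sum_jb_j(T^j-1)$ has
degree less than $f$ and vanishes at $1$, so it is coprime to the $f$th
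cyclotomic polynomial. The two have the common root $g$ modulo $\ell$. Their
resultant is thus a non-zero multiple of $\ell$, of size $O(|\bb|^{f-1})$.
Therefore $\delta(\zeta)\to\infty$ as $\ell\to\infty$.

By~\eqref{eperm}, an element $u\in\Sigma(\zeta)$ satisfies
$ug^j\equiv g^{\pi(j)}+c\bmod\ell$ for all $j$, with $c$ independent of $j$.
Summing over $j$ gives $fc\equiv0$, so $c\equiv0$ and $u$ is a power of $g$.
The prime given by Theorem~\ref{tsplit} therefore satisfies
$p^f\equiv1\bmod\ell$. \qed

\subsection{The orders of $x$ and $x+1$}

Let $B$ be an integer for which Theorem~\ref{tmain} holds with $P=1+x_1-x_2$.
Suppose first that $m\ge B$ and $\varphi(n)>4B^3$. Fix $\zeta_1$ of order $m$.
A relation $\zeta_1^{b_1}\zeta_2^{b_2}=1$ with $0<|\bb|<B$ must have
$b_2\ne0$, so at most $4B^3$ roots of unity $\zeta_2$ satisfy one. Hence we can
find $\zeta_2$ of order $n$ with $\delta(\zeta_1,\zeta_2)\ge B$. Modulo a
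primitive divisor of $1+\zeta_1-\zeta_2$, both $\zeta_1$ and $\zeta_2$ keep
their orders, and $x=\zeta_1$ is as required.

In the remaining pairs, one of $m,n$ is bounded. Here we use Schinzel's
theorem~\cite{Sc}, in the form given in \cite[Theorem~4.2]{BL}: if
$\gamma\in\bar\Q^\times$ is not a root of unity, then for every large $n$ it
has order $n$ modulo some prime $\gp$ of $\Q(\gamma)$.

Fix $m\ne2,3$, and put $\gamma=1+e^{2\pi i/m}$. Then $|\gamma|\ne0,1$, so the
theorem applies. Since $\norm\gp>n$, we have $\gp\nmid m$ for large $n$, and we
take for $x$ the class of $e^{2\pi i/m}$. For fixed $n\ne1,6$ and large $m$, we
argue in the same way with $\gamma=e^{2\pi i/n}-1$, and take for $x$ the class
of~$\gamma$. \qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{BIR} M. Baker, S. Ih and R. Rumely, \emph{A finiteness property of
torsion points}, Algebra Number Theory \textbf{2} (2008), 217--248.

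\bibitem{Ba} A. S. Bang, \emph{Taltheoretiske Unders{\o}gelser}, Tidsskrift for
Math. (5) \textbf{4} (1886), 70--80, 130--137.

\bibitem{BL} Yu. Bilu and F. Luca, \emph{Binary polynomial power sums vanishing
at roots of unity}, Acta Arith. \textbf{198} (2021), 195--217.

\bibitem{BMZ} E. Bombieri, D. Masser and U. Zannier, \emph{Anomalous
subvarieties---structure theorems and applications}, Int. Math. Res. Not.
(2007), Art. ID rnm057.

\bibitem{Bo} D. W. Boyd, \emph{Kronecker's theorem and Lehmer's problem for
polynomials in several variables}, J. Number Theory \textbf{13} (1981),
116--121.

\bibitem{DH} V. Dimitrov and P. Habegger, \emph{Galois orbits of torsion points
near atoral sets}, Algebra Number Theory \textbf{18} (2024); arXiv:1909.06051.

\bibitem{EPS} P. Erd\H{o}s, C. Pomerance and E. Schmutz, \emph{Carmichael's
lambda function}, Acta Arith. \textbf{58} (1991), 363--385.

\bibitem{Ha} P. Habegger, \emph{The norm of Gaussian periods}, Q. J. Math.
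\textbf{69} (2018), 153--182.

\bibitem{JLS} R. de Jong, N. Looper and F. Shokrieh, \emph{Integral torsion
points on abelian varieties over function fields}, arXiv:2601.19757.

\bibitem{La} M. Laurent, \emph{\'Equations diophantiennes exponentielles},
Invent. Math. \textbf{78} (1984), 299--327.

\bibitem{Ma} H. B. Mann, \emph{On linear relations between roots of unity},
Mathematika \textbf{12} (1965), 107--117.

\bibitem{Sch} G. Schefer, \emph{$p$-adic equidistribution and an application to
$S$-units}, preprint.

\bibitem{Sc} A. Schinzel, \emph{Primitive divisors of the expression $A^n-B^n$
in algebraic number fields}, J. Reine Angew. Math. \textbf{268/269} (1974),
27--33.

\bibitem{Si} J. H. Silverman, \emph{Divisor divisibility sequences on tori},
Acta Arith. \textbf{177} (2017), 315--345.

\bibitem{TV} J. Tate and J. F. Voloch, \emph{Linear forms in $p$-adic roots of
unity}, Int. Math. Res. Not. (1996), 589--601.

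\bibitem{Zs} K. Zsigmondy, \emph{Zur Theorie der Potenzreste}, Monatsh. Math.
Phys. \textbf{3} (1892), 265--284.

\end{thebibliography}
}

\end{document}
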